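\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem~\ref{thm:main}}
\newtheorem*{corB}{Corollary~\ref{cor:surgery}}
\newtheorem*{conj}{Floer Simple Knot Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HF}{\widehat{HF}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}

\title{Universally Tight Lens Spaces and Knots of Grid Number One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

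\begin{abstract}
A knot of grid number one in a lens space has the smallest possible knot Floer homology. The converse is conjectured, and it would imply the Berge conjecture. We prove the converse in the homology class of every torus knot whose torus framing has rational self-linking at most one in absolute value. In such a class the torus knot is the only knot of rational genus less than $1/2$, and any one of its nontrivial L-space surgeries determines it. The proof uses the two tight contact structures that a fibered Floer simple knot supports, one for each orientation, to build a symplectic ruled surface. A holomorphic section then gives a ribbon concordance from a torus knot. The classes of hyperbolic simple knots are not treated, and the Berge conjecture is not proved here.
\end{abstract}
\maketitle

\section{Introduction}

Each homology class of a lens space $L$ of order $p$ contains exactly one knot of grid number one, called the \emph{simple} knot in that class. Its knot Floer homology has rank $p$, which is the least possible. Any knot $K\subset L$ with $\operatorname{rk}\HFK(L,K)=p$ is called \emph{Floer simple}.

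Baker and Grigsby \cite{BG} related lens space grid diagrams to the universally tight contact structure $\xi_{\UT}$, and proposed contact topology as a way of bounding grid number from above. In this article we obtain such a bound, the optimal one, in a family of homology classes. Say that a simple closed curve on the Heegaard torus of $L$ is a \emph{torus knot of type $(a,b)$} if its geometric intersection numbers with the two meridians are $a$ and $b$. Write $\|K\|$ for the rational genus.

\begin{theoremA}
Let $T$ be a torus knot of type $(a,b)$ in a lens space $L$ of order $p$, where $a,b\ge2$ and $ab\le p$. For a knot $K\subset L$ homologous to $T$, the following are equivalent:
\begin{enumerate}
\item $K$ is Floer simple;
\item $\|K\|<1/2$;
\item $K$ minimizes rational genus in its homology class;
\item $K$ has grid number one;
\item $K$ is isotopic to $T$.
\end{enumerate}
\end{theoremA}

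The number $ab/p$ is, up to sign, the self-linking of $T$ in its torus framing. The knot $K$ need not generate $H_1(L)$, and nothing is assumed about its Dehn surgeries. The condition $ab\le p$ holds for the lift of every crossing arc of an alternating four-plat diagram; see Section~\ref{sec:calc}. The omitted case $\min(a,b)=1$ is that of a core of a Heegaard solid torus.

Here is the plan of the proof. A Floer simple knot $K$ in the class of $T$ is fibered. Its open book supports $\xi_{\UT}$ on $L$, and it supports another tight structure on $-L$. We join these two contact manifolds by a symplectic cobordism which contains a sphere of square zero and a disk $\Delta$ bounded by $K$. Filling both ends gives a ruled surface, in which we find a section of square $-1$. When the neck along $L$ is stretched, the inequality $ab\le p$ forces this section to converge to $\Delta$ on one side. The rest of the section gives a ribbon concordance from a torus knot to $K$. An argument of Gordon finishes the proof.

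\subsection{Motivation}
The Berge conjecture \cite{Ber} asserts that a knot in a lens space with an integral $S^3$ surgery has grid number one. Such a knot is Floer simple \cite{Hed,Ras,Gre}, so it would be enough to prove the following.

\begin{conj}[\cite{BGH,Hed}]
A Floer simple knot in a lens space has grid number one.
\end{conj}

Rasmussen \cite{Ras} asked the related question of whether a simple knot is the unique genus minimizer in its class. Ni and Wu \cite{NW} showed that it is a minimizer, and Greene and Ni \cite{GN} showed that it need not be the only one.

The main positive result on uniqueness is due to Baker \cite{Bak}. A knot of order $m$ with a genus $g$ rational Seifert surface having connected boundary is at most one-bridge if $m\ge4g-1$, that is, if $\|K\|<1/4$. More recently Schmalian and Sivek \cite{SS} proved the Berge conjecture in genus at most five. Theorem~\ref{thm:main} applies to classes of unbounded genus whose rational genus comes arbitrarily close to $1/2$.

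The theorem has a consequence in the spirit of the Berge conjecture. Slopes on homologous knots are identified using rational linking numbers.

\begin{corB}
Let $T$ be as in Theorem~\ref{thm:main}, and let $K$ be homologous to $T$. Suppose that, for some slope other than the meridian, surgery on $K$ and surgery on $T$ give the same oriented L-space. Then $K$ is isotopic to $T$.
\end{corB}

\noindent This applies to the reducible surgery on $T$ and to all its nontrivial lens space surgeries.

\subsection{Earlier ideas used in the proof}
Hedden and Plamenevskaya \cite{HP} noticed that a knot with an $S^3$ surgery supports tight contact structures for both orientations, and suggested using this on the Berge conjecture. Cornwell \cite{Cor} showed that if one of these is universally tight, then the knot is homologous to the dual of a torus knot. The cobordism of Section~\ref{sec:cob} is a version, for rational open books, of a construction of Gay \cite{Gay}. The use of a square zero sphere goes back to McDuff \cite{McD}, and the ribbon property of holomorphic curves is familiar from the work of Rudolph \cite{Rud}. Lemma~\ref{lem:gordon} adapts \cite[Section~3]{Gor} to lens spaces.

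\section{Notation and Orientation Conventions}\label{sec:conv}

As in \cite{BG}, we write $L$ as the quotient of the unit sphere in $\C^2$ by $(u_1,u_2)\mapsto(e^{2\pi i/p}u_1,e^{2\pi iq/p}u_2)$. The co-oriented structure $\xi_{\UT}$ is the quotient of the standard one. Knots are oriented, $\lk$ is the rational linking number in $L$, and Floer homology has coefficients in $\Z/2$.

Let $K$ have order $m$ in $H_1(L)$, exterior $M$ and meridian $\mu$. If $F$ is a rational Seifert surface of maximal Euler characteristic whose boundary covers $K$ with degree $m$, then $\|K\|=\max\{0,-\chi(F)\}/2m$. We call $K$ \emph{fibered} if there is a fibration $\vartheta\colon M\to\R/\Z$ with connected fiber $F$. We then put $\theta=d\vartheta$, with the sign chosen so that
\begin{equation}\label{eq:lk}
\lk(\gamma,K)=\frac1m\int_\gamma\theta\qquad\text{for every loop }\gamma\subset M.
\end{equation}

A contact structure is \emph{supported} by $K$ if it has a contact form whose Reeb field is positively tangent to $K$ and positively transverse to the fibers. Such a structure exists and is unique up to isotopy \cite{BEV}. We write $\xi_+(K)$ and $\xi_-(K)$ for the structures supported on $L$ and on $-L$. The rational self-linking number of $K$ in $\xi_+(K)$ is \cite{BE}
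\begin{equation}\label{eq:sl}
\slk(K)=-\chi(F)/m .
\end{equation}

Let $V$ be a compact oriented $4$--manifold with $\partial V=\pm L$. A properly embedded surface $C$ defines a class $[C]\in H_2(V,\partial V;\Q)=H_2(V;\Q)$. If $C$ and $C'$ have disjoint boundaries and algebraic intersection number $C\cdot C'$, then
\begin{equation}\label{eq:int}
[C]\cdot[C']=C\cdot C'\mp\lk(\partial C,\partial C').
\end{equation}
Suppose that $V$ is symplectic, with convex boundary for the upper sign and concave boundary for the lower sign. If $C$ is an embedded symplectic disk which near the boundary is the Liouville cylinder over a positive transverse knot $\zeta$, then the adjunction formula reads
\begin{equation}\label{eq:adj}
\langle c_1(V),[C]\rangle=1+[C]^2\pm\slk(\zeta).
\end{equation}

\section{$\xi_{\UT}$ and Floer Simple Knots}

\subsection{The Torus Knot}\label{sec:torus}
Fix $T$ as in Theorem~\ref{thm:main}. Its class is $\pm a$ or $\pm b$ times a generator of $H_1(L)$, so $[T]\ne0$. The statement of the theorem does not depend on the orientation of $L$. We may therefore conjugate $u_1$, $u_2$ or both, changing $q$ accordingly, and assume that $T$ lifts to the oriented link of the curve
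\[
u_1^a=u_2^b .
\]

\begin{lemma}\label{lem:torus}
The knot $T$ is fibered and $\xi_+(T)=\xi_{\UT}$. Its fiber $F_T$ satisfies
\[
-\chi(F_T)/m=(ab-a-b)/p,
\]
and its push-off along the Heegaard torus links it $ab/p$ times. In particular $\|T\|<1/2$.
\end{lemma}

\begin{proof}
The deck group multiplies $u_1^a-u_2^b$ by a character, so the Milnor fibration descends to $L$. The contact form
\[
(r_1^2\,d\theta_1+r_2^2\,d\theta_2)/(br_1^2+ar_2^2)
\]
has Reeb field $b\,\partial_{\theta_1}+a\,\partial_{\theta_2}$, which is tangent to the link and positively transverse to the Milnor fibers. The preimage of $F_T$ consists of $m$ Milnor fibers, each of Euler characteristic $a+b-ab$. The lifts of $T$ and its push-off have linking number $ab$ in $S^3$.
\end{proof}

\subsection{The Two Contact Structures}
Let $A$ be the rational Alexander grading, normalized to be symmetric about $0$. We use the following results, as stated by Ni and Wu \cite[Theorems~1.1, 2.2 and 2.3, Corollary~3.4]{NW}.
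\begin{enumerate}
\item[(F1)] $2A_{\max}=1-\chi(F)/m$, and $K$ is fibered exactly when $\HFK$ has rank one in grading $A_{\max}$.
\item[(F2)] If $K$ is Floer simple, its generator in the Spin$^c$ structure $\s$ has Alexander grading
\[
A(\s)=\tfrac12\bigl(d(L,\s)-d(L,\bar\s+\mathrm{PD}[K])\bigr).
\]
\item[(F3)] Every rational Seifert surface $F'$ of degree $m$ for a knot homologous to $K$ satisfies $1-\chi(F')/m\ge2\max_{\s}A(\s)$.
\end{enumerate}
Thus a Floer simple knot maximizes $\chi(F)$ in its homology class. The next lemma is known (compare \cite{Hed,Ras,NW}), and we include its short proof.

\begin{lemma}\label{lem:half}
If $\|K\|<1/2$, then $K$ is Floer simple.
\end{lemma}

\begin{proof}
By (F1), the Alexander gradings span an interval of length less than $2$. So $\HFK(L,K,\s)=V_0\oplus V_1$ lies in two consecutive gradings. Consider the vertical differential $V_1\to V_0$ and the horizontal differential $V_0\to V_1$ of the reduced complex. Each has homology of rank one, so each has the same rank $r$, where $\dim V_0+\dim V_1=2r+1$. Both composites vanish because $\partial^2=0$. Hence $2r\le\dim V_i$ for $i=0,1$, and $r=0$.
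\end{proof}

\begin{proposition}\label{prop:contact}
Let $K$ be Floer simple and homologous to $T$. Then $K$ is fibered, with $\chi(F)=\chi(F_T)$. The structure $\xi_+(K)$ is isotopic to $\xi_{\UT}$, and $\xi_-(K)$ has a simply connected Stein filling.
\end{proposition}

\begin{proof}
The knot $T$ is Floer simple by Lemmas~\ref{lem:torus} and~\ref{lem:half}. By (F2), the generators for $K$ and $T$ have the same Alexander grading in each Spin$^c$ structure. The first assertion follows from (F1).

By \cite[Theorem~1.1]{HP}, the contact invariant of $\xi_+(K)$ is the image in $\HF(-L)$ of the generator in the lowest filtration level. For a Floer simple knot every generator survives. So the invariant is nonzero, and $\xi_+(K)$ is tight. The invariant lies in the same rank one summand of $\HF(-L)$ as that of $\xi_+(T)$. The two plane fields therefore have the same Spin$^c$ structure and the same three-dimensional invariant, so they are homotopic. Homotopic tight structures on a lens space are isotopic \cite{Gir,Hon}.

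The knot $K$ is also Floer simple in $-L$, so $\xi_-(K)$ is tight. Every tight structure on a lens space is obtained by Legendrian surgery on a link in the standard $S^3$ \cite{Gir,Hon}. This gives the filling.
\end{proof}

\section{Rational Open Books and Ruled Surfaces}

\subsection{Constructing a Cobordism from an Open Book}\label{sec:cob}

\begin{proposition}\label{prop:cob}
Let $K\subset L$ be fibered and let $\ell$ be any longitude of $K$. There is a compact symplectic manifold $N$ with $b_1(N)=0$ and two concave boundary components, $(L,\xi_+(K))$ and $(-L,\xi_-(K))$, with the following properties.
\begin{enumerate}
\item The contact form $\lambda$ induced on $L$ is nondegenerate, and its Reeb field is positively transverse to the fibers. The knot $K$ is an elliptic orbit, and its rotation number $\rho$, measured by $\lk(\cdot,K)$, is positive.
\item $N$ contains a symplectic sphere $S$ with $S\cdot S=0$.
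\item $N$ contains a symplectic disk $\Delta$ which near $L$ is the cylinder over $K$. It meets $S$ once, positively and orthogonally, and $[\Delta]^2=\lk(\ell,K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a collar $T^2\times(1-\epsilon,1]$ of $\partial M$, with last coordinate $y$, on which $\theta$ is a constant form. Let $\eta$ be the constant form with $\eta(\mu)=0$ and $\eta(\ell)=1$. It is positive on $\partial F$. By the Thurston--Winkelnkemper argument (see \cite{BEV}), there is a $1$--form $\beta$ on $M$ which equals $y\eta$ near $\partial M$ and has $d\beta>0$ on every fiber. Take $c$ so large that $c\theta+\beta$ is a positive contact form and $-c\theta+\beta$ is a negative one. On $[c,2c]\times M$, with first coordinate $x$, the form
\[
\omega=dx\wedge\theta+d\beta
\]
is symplectic. It has the two primitives
\[
\lambda_+=x\theta+\beta,\qquad\lambda_-=(x-3c)\theta+\beta .
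\]

Near $\partial M$ we have $\omega=dx\wedge\theta+dy\wedge\eta$, and we extend this toric model. Let $\Gamma_+$ be an arc in the $(x,y)$--plane from $(c,1)$ to $(0,2)$, with $x'\le0$ and $y'>0$. Make it vertical at the start and straight, with negative irrational slope, at the end. Let $\Gamma_-$ be its reflection in the line $x=3c/2$. For large $h$, let $\Omega$ be the region bounded by $\Gamma_\pm$, the segment $[c,2c]\times\{1\}$, and segments of the three lines
\[
x=0,\qquad x=3c,\qquad \theta(\ell)x+y=h .
\]
Attach $\Omega\times T^2$ to $[c,2c]\times M$. Collapse the circles $\mu$ over the first two lines and the circles $\ell$ over the third. These are symplectic cuts. The result $N$ is smooth at the two top corners because $\mu$ and $\ell$ form a basis of $H_1(T^2)$. The map $H_1(M)\to H_1(N)$ is onto and kills $\mu$, so $b_1(N)=0$.

Each boundary component of $N$ is $M$ filled along $\mu$. Over $\Omega$, the Liouville field of $\lambda_+$ is $x\partial_x+y\partial_y$. It is tangent to $x=0$ and points into $\Omega$ along $\Gamma_+$. Hence the component containing $\Gamma_+$ is a concave copy of $L$, with contact form induced by $\lambda_+$. Along $\Gamma_+$ its Reeb field $R$ satisfies
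\[
\theta(R)=\frac{y'}{xy'-yx'}>0,\qquad \eta(R)=\frac{-x'}{xy'-yx'}\ge0 ,
\]
and on $M$ it is transverse to the fibers because $d\beta>0$ there. So the contact structure is $\xi_+(K)$. Near $K$ the flow is an irrational rotation, and \eqref{eq:lk} gives $\rho=-y'/(mx')>0$. A small perturbation of the boundary, supported away from $K$, makes the form nondegenerate and preserves these properties. The same argument with $\lambda_-$ shows that the other component is concave and equals $(-L,\xi_-(K))$.

Let $S$ be the sphere over the top edge. The adjacent edges have opposite normals, so $S\cdot S=0$. Let $\Delta$ be the disk over the edge $x=0$. A family of $\ell$--circles over a nearby vertical segment sweeps out a disjoint push-off of $\Delta$ with boundary $\ell$. By \eqref{eq:int}, $[\Delta]^2=\lk(\ell,K)$.
\end{proof}

\subsection{Filling the Two Ends}\label{sec:fill}
From here through Section~\ref{sec:ribbon}, $K$ is Floer simple and homologous to $T$. By Proposition~\ref{prop:contact}, we may isotope $K$ so that $\ker\lambda=\xi_{\UT}$. The self-linking of a knot modulo $\Z$ depends only on its homology class. We can therefore choose $\ell$ so that
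\begin{equation}\label{eq:delta}
[\Delta]^2=\frac{ab}{p}-1\le0 .
\end{equation}
Glue a rescaled simply connected Stein filling of $\xi_-(K)$ to $N$. Call the result $Z$. Its only boundary component is the concave copy of $L$.

We fill $L$ with a resolution of $\C^2/\Z_p$. This is a toric singularity, and the class of $T$ on the Heegaard torus is a primitive vector in the interior of its cone. Choose a toric resolution $\widehat P$ whose fan contains this vector. The exceptional set is a connected chain $E=E_1\cup\dots\cup E_k$ of holomorphic spheres.

Identify $\widehat P\setminus E$ with $\R\times L$ using $s=\log(|u_1|^2+|u_2|^2)$. Let $J_0$ be the complex structure, and put $\alpha_0=-ds\circ J_0$, a contact form for $\xi_{\UT}$. As usual, $\widehat P$ has a K\"ahler form equal to the flat form $d(e^s\alpha_0)$ for $s\ge-1$.

Choose contact forms $\alpha_s=g_s\alpha_0$ with $\alpha_s=\alpha_0$ for $s\le0$ and $\alpha_s=\lambda$ for $s\ge s_1$. Take $s_1$ large enough that $1+\partial_s\log g_s>0$. On $s\ge0$, replace the symplectic form by
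\[
d(e^s\alpha_s)=e^s\bigl((1+\partial_s\log g_s)\,ds\wedge\alpha_s+d_L\alpha_s\bigr).
\]
Replace $J_0$ there by the compatible structure $J$ which agrees with $J_0$ on $\xi_{\UT}$ and sends $\partial_s$ to the Reeb field of $\alpha_s$. Then $-d(e^s)\circ J=e^s\alpha_s$. It follows that
\begin{equation}\label{eq:psh}
e^s\text{ is strictly $J$--plurisubharmonic on all of }\widehat P\setminus E=\R\times L .
\end{equation}

Let $P=E\cup\{s\le s_1+1\}$. After rescaling $Z$, form the closed symplectic manifold
\[
X=P\cup_LZ .
\]
Extend $J$ to a compatible structure on $X$ which is cylindrical near $L$ and makes $S$ and $\Delta$ holomorphic.

We have $b_1(X)=0$, and $X$ contains the square zero sphere $S$. We use the following results of McDuff \cite{McD} (see also \cite{Wen}).
\begin{enumerate}
\item[(M1)] For a generic compatible almost complex structure, the curves in the class $[S]$ are the fibers of a Lefschetz fibration $X\to S^2$. Each singular fiber is a pair of exceptional spheres. In particular $b_2^+(X)=1$.
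\item[(M2)] For every compatible almost complex structure, each point of $X$ lies on a stable holomorphic curve of genus zero in the class $[S]$.
\item[(M3)] For every compatible almost complex structure, the class of a symplectic exceptional sphere contains a stable holomorphic curve of genus zero.
\end{enumerate}

\subsection{An Exceptional Section}
The proper transform of $\{u_1^a=u_2^b\}/\Z_p$ is the closure of a one-parameter subgroup of the complex torus. By our choice of fan it is smooth, and it is disjoint from its nearby translates. It meets $P$ in a symplectic disk $D$ bounded by $T$. By \eqref{eq:int} and Lemma~\ref{lem:torus}, $[D]^2=-ab/p$. Since $[K]=[T]$, there is a class $B\in H_2(X;\Z)$ which restricts to $[D]$ in $H_2(P,L;\Z)$ and to $[\Delta]$ in $H_2(Z,L;\Z)$.

\begin{lemma}\label{lem:exc}
The class $B$ contains a symplectic exceptional sphere, and $B\cdot S=1$.
\end{lemma}

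\begin{proof}
We have $B\cdot S=\Delta\cdot S=1$ and $B^2=[D]^2+[\Delta]^2=-1$. By \eqref{eq:sl} and Proposition~\ref{prop:contact}, $\slk(K)=\slk(T)$. So \eqref{eq:adj} gives
\[
\langle c_1(X),B\rangle=\bigl(1+[D]^2+\slk(T)\bigr)+\bigl(1+[\Delta]^2-\slk(K)\bigr)=1 .
\]

Fix a generic almost complex structure, and let $K_X$ be the canonical class. We have $b_2^+=1$, $b_1=0$ and $B^2+\langle c_1,B\rangle=0$. By the wall crossing formula \cite{LL} and Taubes' theorem \cite{Tau}, one of $B$ and $K_X-B$ is represented by a holomorphic curve, possibly reducible and with multiplicities. Every holomorphic curve meets $[S]$ nonnegatively by (M1), whereas $(K_X-B)\cdot S=-3$. So $B$ is represented.

Exactly one component of this curve meets the generic fiber. It is a section, hence a sphere, and by genericity it has $c_1\ge1$. Any other component is a fiber or an exceptional sphere in a fiber, and also has $c_1\ge1$. The total is $1$, so the section is the whole curve. It is embedded by the adjunction formula.
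\end{proof}

\section{Holomorphic Sections and Ribbon Concordance}

\subsection{Stretching the Neck}
Let $\widehat Z$ be $Z$ with a negative cylindrical end attached, and let $\widehat\Delta$ be the holomorphic plane extending $\Delta$. A finite energy curve $C$ in $\widehat Z$ has a class $[C]\in H_2(Z;\Q)$.

\begin{lemma}\label{lem:pos}
Let $C\ne\widehat\Delta$ be an irreducible, somewhere injective, finite energy $J$--holomorphic curve in $\widehat Z$. Then $[C]\cdot[\Delta]\ge0$. The inequality is strict if $C$ has a puncture.
\end{lemma}

\begin{proof}
Cut $C$ off at a very negative level, and let $\zeta$ be the resulting link, oriented along the Reeb flow. By \eqref{eq:int} and positivity of intersections, $[C]\cdot[\Delta]\ge\lk(\zeta,K)$. It suffices to show that each component $\zeta_0$ of $\zeta$ links $K$ positively.

If the corresponding end converges to a cover of an orbit other than $K$, this follows from \eqref{eq:lk}, since $\theta(R)>0$. Suppose it converges to the $j$--fold cover of $K$. By unique continuation, the end does not lie in the cylinder over $K$. So $\zeta_0$ is a braid around $K$. At a negative end, the winding number of this braid with respect to any framing is at least $j$ times the rotation number in that framing \cite{HWZ}. Therefore $\lk(\zeta_0,K)\ge j\rho>0$.
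\end{proof}

\subsection{Constructing a Ribbon Concordance from a Section}\label{sec:ribbon}
A concordance in $L\times[0,1]$ from $K_0\subset L\times\{0\}$ to $K_1\subset L\times\{1\}$ is \emph{ribbon} if the height function on it is Morse with no interior local maxima.

\begin{proposition}\label{prop:ribbon}
There is a ribbon concordance from a torus knot to $K$.
\end{proposition}

\begin{proof}
Let $J_n$ be obtained from $J$ by inserting a neck of length $n$ along $L$. By Lemma~\ref{lem:exc} and (M3), there is a stable $J_n$--holomorphic curve $C_n$ of genus zero in the class $B$. By the compactness theorem of \cite{BEHWZ}, a subsequence converges to a holomorphic building. Its top level lies in $\widehat Z$ and has relative class $[\Delta]$. Since $[K]\ne0$ in $H_1(L)$, the top level has a puncture.

\smallskip
\noindent\textbf{Step 1: The top level is $\widehat\Delta$.}
If no component covered $\widehat\Delta$, then Lemma~\ref{lem:pos} would give $[\Delta]^2>0$, contrary to \eqref{eq:delta}. So $\widehat\Delta$ occurs. Every component meets $[S]$ nonnegatively and the total is $1$, so $\widehat\Delta$ occurs with total multiplicity one.

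The remaining components have total class $0$ in $H_2(Z;\Q)$. By Lemma~\ref{lem:pos} they have no punctures. They are thus closed curves of total area zero, hence constant.

It follows that for large $n$ there is a level $\{s=\sigma\}$ in the neck which $C_n$ meets transversely in a single circle, $C^1$--close to $K$. The part of $C_n$ above this level is a disk. Fix such an $n$, and let $\Sigma$ be the irreducible component of $C_n$ containing this disk. Then $\Sigma\cdot S=1$.

\smallskip
\noindent\textbf{Step 2: $\Sigma$ is embedded and meets $E$ once.}
For $z\in X$, let $\Phi_z$ be a $J_n$--holomorphic curve in the class $[S]$ through $z$, given by (M2). Each of its components meets $[S]$ nonnegatively and the sum is zero. So $\Sigma$ is not among them. Since $\Sigma\cdot\Phi_z=1$, positivity of intersections shows that $\Sigma$ has a single smooth branch at each of its points. Thus $\Sigma$ is embedded.

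Now take $z\in E$. Each $E_i$ has $E_i\cdot S=0$. So if $E_i$ meets $\Phi_z$, it is a component of $\Phi_z$. As $E$ is connected, $E\subset\Phi_z$. Hence $\Sigma$ meets $E$ in at most one point, and such an intersection is transverse and occurs at a smooth point of $E$.

The part of $\Sigma$ below the level $\sigma$ is a disk bounded by a knot isotopic to $K$. This disk cannot lie in $\R\times L$, because $[K]\ne0$. So it meets exactly one $E_i$, in one point.

\smallskip
\noindent\textbf{Step 3: The concordance.}
Near $E$ the almost complex structure is that of the resolution. There $\Sigma$ is a smooth complex curve transverse to $E_i$. For $\sigma_0\ll0$, its intersection with $\{s=\sigma_0\}$ is therefore isotopic to a fiber of the normal circle bundle of $E_i$. In the boundary of a linear plumbing, such a fiber is a torus knot.

The annulus $\Sigma\cap\{\sigma_0\le s\le\sigma\}$ joins this torus knot to $K$. By \eqref{eq:psh}, which persists in the neck, $e^s$ is strictly subharmonic on it. After a small perturbation, the height function is Morse with critical points of index $0$ and $1$ only.
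\end{proof}

\subsection{Rigidity of the Concordance}

\begin{lemma}\label{lem:gordon}
Let $K'$ and $K$ be fibered knots in $L$, with fibers $F'$ and $F$ such that $1\le b_1(F)\le b_1(F')$. If there is a ribbon concordance from $K'$ to $K$, then a homeomorphism of $L$ carries $K'$ to $K$.
\end{lemma}

\begin{proof}
We follow Gordon \cite{Gor}. Let $M'$, $M$ and $W$ be the exteriors of $K'$, $K$ and the concordance. The inclusions of $M'$ and $M$ into $W$ are homology equivalences. The manifold $W$ is built from $M'\times I$ with equally many $1$-- and $2$--handles. Dually, it is built from $M\times I$ with $2$-- and $3$--handles, so $\pi_1(M)\to\pi_1(W)$ is onto.

Pass to the infinite cyclic covers, where $\widetilde M\simeq F$ and $\widetilde M'\simeq F'$. The rational chain complex of $(\widetilde W,\widetilde M')$ is given by one square matrix over $\Q[t^{\pm1}]$. This matrix is invertible at $t=1$, so it is injective. Hence $H_2(\widetilde W;\Q)=0$, and $H_1(F';\Q)$ injects into $H_1(\widetilde W;\Q)$. Since $\pi_1(F)\to\pi_1(\widetilde W)$ is onto,
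\[
b_1(F')\le b_1(\widetilde W)\le b_1(F)\le b_1(F') .
\]

So $\pi_1(F)\to\pi_1(\widetilde W)$ is an isomorphism on $H_1(\,\cdot\,;\Q)$ and is onto on $H_2(\,\cdot\,;\Q)$. By Stallings' theorem \cite{Sta}, it is injective modulo each term of the rational lower central series. Free groups are residually torsion-free nilpotent, so it is injective. Thus $\pi_1(M)\to\pi_1(W)$ is an isomorphism.

As $M$ is aspherical, there is a retraction $W\to M$ which collapses the side $T^2\times I$ of $\partial W$ onto $\partial M$. Its restriction $f\colon M'\to M$ is a homeomorphism on the boundary and preserves meridians. So $f$ has degree one and is onto on $\pi_1$. It induces a surjection $\pi_1(F')\to\pi_1(F)$ between free groups of equal rank, which must be an isomorphism.

Hence $f$ is a homotopy equivalence. By Waldhausen's theorem \cite{Wald}, it is homotopic rel boundary to a homeomorphism, and this extends over $L$.
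\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $T$ be a torus knot of type $(a,b)$ in a lens space $L$ of order $p$, where $a,b\ge2$ and $ab\le p$. For a knot $K\subset L$ homologous to $T$, the following are equivalent:
\begin{enumerate}
\item $K$ is Floer simple;
\item $\|K\|<1/2$;
\item $K$ minimizes rational genus in its homology class;
\item $K$ has grid number one;
\item $K$ is isotopic to $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:torus} gives (5)$\Rightarrow$(2) and (3)$\Rightarrow$(2). Lemma~\ref{lem:half} gives (2)$\Rightarrow$(1), and (F1)--(F3) give (1)$\Rightarrow$(3). The implication (4)$\Rightarrow$(1) is immediate from the diagram.

Assume (1). By Proposition~\ref{prop:ribbon}, there is a ribbon concordance from a torus knot $K'$ to $K$. The knot $K'$ is homologically essential, so it is fibered, as in Lemma~\ref{lem:torus}. Its fiber satisfies $\chi(F')\le\chi(F)$ by (F1)--(F3). Also $\chi(F)=\chi(F_T)\le0$. By Lemma~\ref{lem:gordon}, $K$ lies on a Heegaard torus of $L$, and this torus is unique up to isotopy \cite{Bon}.

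Both $K$ and $T$ are thus Floer simple knots with one-bridge presentations. Such knots are simple \cite[Section~3]{Hed}, which gives (4). Each homology class contains only one simple knot, which gives (5).
\end{proof}

\section{Dehn Surgery}

For homologous knots $K$ and $T$, identify the first homology groups of the boundary tori by matching meridians, and matching longitudes with equal rational self-linking.

\begin{corollary}\label{cor:surgery}
Let $T$ be as in Theorem~\ref{thm:main}, and let $K$ be homologous to $T$. Suppose that, for some slope other than the meridian, surgery on $K$ and surgery on $T$ give the same oriented L-space. Then $K$ is isotopic to $T$.
\end{corollary}

\begin{proof}
We show that $K$ is Floer simple. Let $\mathcal A_K$ be the symmetrized Alexander polynomial of the exterior, normalized by $\mathcal A_K(1)=1$. Walker's surgery formula \cite{Walk} expresses the change in the Casson--Walker invariant as a nonzero multiple of $\mathcal A_K''(1)$ plus a correction. The multiplier and the correction depend only on the meridian, the slope, and the kernel of $H_1(\partial M)\to H_1(M)$. These agree for $K$ and $T$, so $\mathcal A_K''(1)=\mathcal A_T''(1)$.

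Sum over a homogeneous basis of $\HFK(L,K)$, with signs $\varepsilon$ chosen so that each Spin$^c$ structure has Euler characteristic $1$. By \cite{FJR},
\[
\sum_{y}\varepsilon(y)\,t^{A(y)}=\frac pm\,\mathcal A_K(t^{1/m})\,\frac{t^{1/2}-t^{-1/2}}{t^{1/2m}-t^{-1/2m}} .
\]
So the second moment $\sum\varepsilon(y)A(y)^2$ is the same for $K$ as for $T$. For $T$ it equals $\sum_\s A(\s)^2$, in the notation of (F2).

The L-space slopes of $K$ form an interval \cite{RR}. It contains $\mu$ and one other slope, so it contains a longitude. By \cite[Lemma~3.2]{RR}, each $\HFK(L,K,\s)$ is then a staircase. That is, it has generators of alternating signs in gradings $n_0>n_1>\dots>n_{2j}$, and consecutive ones are joined alternately by horizontal and vertical arrows. The two end generators span the vertical and horizontal homologies. Adding up the Maslov grading shifts from one end to the other gives
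\[
\sum_i(-1)^in_i=\tfrac12\bigl(d(L,\s)-d(L,\bar\s+\mathrm{PD}[K])\bigr)=A(\s).
\]

If $j\ge1$, replace $n_0,n_1,n_2$ by the single term $n_0-n_1+n_2$. The sequence remains decreasing and keeps its alternating sum. Its alternating sum of squares drops by $2(n_0-n_1)(n_1-n_2)>0$. By induction,
\[
\sum_i(-1)^in_i^2\ge A(\s)^2,
\]
with equality only if $j=0$. The sums of the two sides over $\s$ agree. So $j=0$ for every $\s$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Calculations}\label{sec:calc}

We finish by describing the torus knots with $ab\le p$, and the limits of the method.

\begin{proposition}\label{prop:examples}
A torus knot $T\subset L$ of type $(a,b)$ satisfies $ab\le p$ in each of the following cases.
\begin{enumerate}
\item $\pm L$ is surgery on a linear chain of unknots with framings at most $-2$, and $T$ is the meridian of a component with framing at most $-3$.
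\item $L$ is the branched double cover of an alternating four-plat, and $T$ is the lift of a crossing arc.
\item $T$ has a surgery, at distance one from its torus framing and different from the meridian, whose first homology has order $p'\le p$ with $p+p'\ne ab$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let the framing be $-w$. The numbers $a$ and $b$ are the absolute determinants of the two chains left after deleting that component. Expanding the full determinant gives $p=wab-a'b-ab'$, with $0\le a'<a$ and $0\le b'<b$. So $p>(w-2)ab$.

(2) The crossing arc is isotopic into a bridge sphere, so its lift is a torus knot. Surgery along the torus framing has first homology of order $ab$, and it covers one of the two smoothings of the crossing. In an alternating diagram, the determinants of the two smoothings add up to $p$.

(3) The slopes at distance one from the torus framing give orders $|p+jab|$ for $j\in\Z$. At most two of these slopes give order less than $ab$, and if two do, their orders add up to $ab$.
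\end{proof}

For example, take the chain with a central framing $-3$ and $n-1$ framings $-2$ on each side. Let $T$ be the central meridian. Then $a=b=n$ and $p=n^2+2n$, so
\[
\|T\|=\frac{n-2}{2(n+2)} .
\]
This exceeds $1/4$ for $n>6$ and tends to $1/2$. The knot has order $n+2$, so it does not generate $H_1(L)$, and no knot in its class has a homology sphere surgery. By Theorem~\ref{thm:main}, every other knot in its class has rational genus at least $1/2$.

\begin{remark}
Some bound on $ab/p$ is necessary for the implication (3)$\Rightarrow$(5). The class of order two in $L(8,1)$ contains a torus knot of type $(4,4)$, with $ab=2p$. It also contains a non-simple genus minimizer \cite{GN}.

The Floer Simple Knot Conjecture predicts that (1)$\Rightarrow$(4) holds in every class. Our argument stops at two points. If $ab>p$, then $[\Delta]^2>0$, and Step 1 of Proposition~\ref{prop:ribbon} fails. If neither $\xi_+(K)$ nor $\xi_-(K)$ is universally tight, then the resolution $P$ is not available as a filling. By \cite{Cor}, the second situation occurs for the duals of all hyperbolic Berge knots.
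\end{remark}

\begin{thebibliography}{BEHWZ}

\bibitem[Bak]{Bak} K.~L. Baker, \emph{Small genus knots in lens spaces have small bridge number}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem[BE]{BE} K.~L. Baker and J.~B. Etnyre, \emph{Rational linking and contact geometry}, Progr. Math. \textbf{296} (2012); arXiv:0901.0380.

\bibitem[BEV]{BEV} K.~L. Baker, J.~B. Etnyre and J.~Van Horn-Morris, \emph{Cabling, contact structures and mapping class monoids}, J. Differential Geom. \textbf{90} (2012).

\bibitem[BG]{BG} K.~L. Baker and J.~E. Grigsby, \emph{Grid diagrams and Legendrian lens space links}, J. Symplectic Geom. \textbf{7} (2009); arXiv:0804.3048.

\bibitem[BGH]{BGH} K.~L. Baker, J.~E. Grigsby and M.~Hedden, \emph{Grid diagrams for lens spaces and combinatorial knot Floer homology}, Int. Math. Res. Not. (2008).

\bibitem[Ber]{Ber} J.~Berge, \emph{Some knots with surgeries yielding lens spaces}, arXiv:1802.09722.

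\bibitem[Bon]{Bon} F.~Bonahon, \emph{Diff\'eotopies des espaces lenticulaires}, Topology \textbf{22} (1983).

\bibitem[BEHWZ]{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. \textbf{7} (2003).

\bibitem[Cor]{Cor} C.~R. Cornwell, \emph{Berge duals and universally tight contact structures}, arXiv:1411.3711.

\bibitem[FJR]{FJR} S.~Friedl, A.~Juh\'asz and J.~Rasmussen, \emph{The decategorification of sutured Floer homology}, J. Topol. \textbf{4} (2011).

\bibitem[Gay]{Gay} D.~T. Gay, \emph{Explicit concave fillings of contact three-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{133} (2002).

\bibitem[Gir]{Gir} E.~Giroux, \emph{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. \textbf{141} (2000).

\bibitem[Gor]{Gor} C.~McA. Gordon, \emph{Ribbon concordance of knots in the $3$-sphere}, Math. Ann. \textbf{257} (1981).

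\bibitem[Gre]{Gre} J.~E. Greene, \emph{The lens space realization problem}, Ann. of Math. \textbf{177} (2013).

\bibitem[GN]{GN} J.~E. Greene and Y.~Ni, \emph{Non-simple genus minimizers in lens spaces}, arXiv:1305.0517.

\bibitem[Hed]{Hed} M.~Hedden, \emph{On Floer homology and the Berge conjecture on knots admitting lens space surgeries}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem[HP]{HP} M.~Hedden and O.~Plamenevskaya, \emph{Dehn surgery, rational open books and knot Floer homology}, Algebr. Geom. Topol. \textbf{13} (2013); arXiv:1105.0905.

\bibitem[HWZ]{HWZ} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem[Hon]{Hon} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000).

\bibitem[LL]{LL} T.-J. Li and A.~Liu, \emph{General wall crossing formula}, Math. Res. Lett. \textbf{2} (1995).

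\bibitem[McD]{McD} D.~McDuff, \emph{The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[NW]{NW} Y.~Ni and Z.~Wu, \emph{Heegaard Floer correction terms and rational genus bounds}, Adv. Math. \textbf{267} (2014); arXiv:1205.7053.

\bibitem[Ras]{Ras} J.~Rasmussen, \emph{Lens space surgeries and L-space homology spheres}, arXiv:0710.2531.

\bibitem[RR]{RR} J.~Rasmussen and S.~D. Rasmussen, \emph{Floer simple manifolds and L-space intervals}, Adv. Math. \textbf{322} (2017).

\bibitem[Rud]{Rud} L.~Rudolph, \emph{Algebraic functions and closed braids}, Topology \textbf{22} (1983).

\bibitem[SS]{SS} M.~Schmalian and S.~Sivek, \emph{Lens space surgeries on knots of small genus}, arXiv:2609.39260.

\bibitem[Sta]{Sta} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965).

\bibitem[Tau]{Tau} C.~H. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. \textbf{9} (1996).

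\bibitem[Wald]{Wald} F.~Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968).

\bibitem[Walk]{Walk} K.~Walker, \emph{An extension of Casson's invariant}, Ann. of Math. Studies \textbf{126}, Princeton, 1992.

\bibitem[Wen]{Wen} C.~Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. \textbf{2216}, Springer, 2018.

\end{thebibliography}

\end{document}
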